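\documentclass[12pt, leqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\Dom}{\operatorname{Dom}}

\begin{document}

\title[Singular Monge-Amp\`ere equations and the Euler characteristic]{Singular Monge-Amp\`ere equations on bounded convex domains and the Euler characteristic of convex projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35J96, 35J75, 53A15, 57N16}
\keywords{Singular Monge-Amp\`ere equation, hyperbolic affine sphere, convex projective manifold, Hopf conjecture, $L^2$ harmonic form}

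\begin{abstract}
Using the solution of $\det D^2u=|u|^{-n-2}$ on a general bounded convex domain, we prove the strict Hopf inequality $(-1)^m\chi>0$ for every closed convex projective manifold of dimension $2m$ whose fundamental group is hyperbolic or relatively hyperbolic. This includes all strictly convex manifolds and answers a question of Bucher, Francaviglia and Rago for relatively hyperbolic groups. The proof constructs nonzero square integrable harmonic forms without any smoothness of the boundary. It rests on a weighted estimate in caps, where $|u|$ and $x\cdot Du-u$ play dual roles.
\end{abstract}
\maketitle

\section{Introduction and statements of the main results}

We study the topological information carried by the convex solution of
\begin{equation}\label{MA}
\left\{\begin{alignedat}{2}
\det D^2u&=|u|^{-n-2}\quad&&\text{in }\Omega,\\
u&=0&&\text{on }\p\Omega,
\end{alignedat}\right.
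\end{equation}
where $\Omega\subset\R^n$ ($n\geq2$) is an arbitrary bounded open convex set. Cheng and Yau \cite{CY1,CY2} proved that there is exactly one such solution $u\in C^\infty(\Omega)\cap C(\Ob)$, and that it describes a complete hyperbolic affine sphere. Le \cite{Le} showed that its global H\"older exponent $\frac1{n+1}$ is optimal on general domains, and found the optimal exponent for a related equation involving $x\cdot Du-u$.

A main geometric reason for allowing rough domains is the projective invariance of \eqref{MA}. A \emph{closed convex projective manifold} is a compact quotient $M=\Omega/\Gamma$, where $\Gamma$ is a discrete group of projective transformations acting freely on $\Omega$. If $\Omega$ is an ellipsoid, then $M$ is a hyperbolic manifold. In all other cases $\p\Omega$ is not $C^2$ \cite{Bz}. Benoist \cite{Be} proved that $\Omega$ is strictly convex if and only if $\Gamma$ is Gromov hyperbolic. In every dimension $n\geq4$ there are strictly convex examples with no hyperbolic structure \cite{Kap}, as well as irreducible examples that are not strictly convex and have relatively hyperbolic $\Gamma$ \cite{BV}.

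Let $n=2m$. Hopf's conjecture predicts $(-1)^m\chi(M)>0$ in negative curvature, and the Chern--Hopf--Thurston conjecture predicts $(-1)^m\chi(M)\geq0$ for aspherical manifolds. For convex projective $4$-manifolds, Tamburelli \cite{T1} proved that $\chi\geq0$; see also \cite{OA} for general aspherical $4$-manifolds. Riolo, Seppi and Slavich \cite{RSS} realized every positive even value of $\chi$. Tori are convex projective, so the strict inequality needs a hypothesis. Bucher, Francaviglia and Rago \cite[Question 1.3]{BFR} asked whether $\chi(M)\neq0$ whenever $\Omega$ is irreducible and not symmetric. Their companion question on simplicial volume was settled in \cite{T2}. We know of no earlier general result on the strict inequality for convex projective manifolds of dimension $n\geq6$.

Our main result is the following.

\begin{thm}\label{main}
Let $M=\Omega/\Gamma$ be a closed convex projective manifold of dimension $2m$. Assume that $\Gamma$ is hyperbolic relative to a finite, possibly empty, family of proper subgroups. Then
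$$(-1)^m\chi(M)>0.$$
In particular, this holds whenever $\Omega$ is strictly convex.
\end{thm}

Such a manifold therefore has no nowhere vanishing vector field and does not fiber over the circle.

\begin{rem}
No example is known in which $\Omega$ is irreducible and not symmetric and $\Gamma$ fails to be relatively hyperbolic; see the discussion in \cite{BFR}. Thus Theorem \ref{main} answers their question for all known examples. We do not settle it for other groups, should they exist.
\end{rem}

Theorem \ref{main} comes from an existence theorem on a single convex domain, in which no group appears. Put $N=n+1$ and $V=\R^N$, and let $\cC=\{t(x,1):x\in\Omega,\ t>0\}$. Define
\begin{equation}\label{data}
\phi(t(x,1))=t|u(x)|,\qquad g=-D^2\log\phi,\qquad h=\frac{D^2u}{|u|},\qquad H=\phi^2g.
\end{equation}
Here $h$ is the Blaschke metric on $\Omega$, and $H$ is an inner product on $V$ that depends only on $x\in\Omega$. For $n=2m$, let $E=\Lambda^mV^*$. We denote by $\cH^p(\Omega)$ the space of $E$-valued $p$-forms $\alpha$ on $\Omega$ that are square integrable and satisfy $d\alpha=0$, $d^*\alpha=0$. Norms and adjoints are taken with respect to $h$ and $H$.

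Our second theorem detects these forms from the topology of the boundary.

\begin{thm}\label{exist}
Let $\Omega\subset\R^{2m}$ be a bounded open convex set. Suppose that there are a compact set $S\subset\p\Omega$ and a singular cycle $c$ such that
\begin{enumerate}
\item[(i)] $c$ represents a nonzero class in the reduced homology $\widetilde H_{m-1}(\p\Omega\setminus S;\R)$;
\item[(ii)] no point of $S$ is joined to the support of $c$ by a path made of at most two line segments contained in $\p\Omega$.
\end{enumerate}
Then $\cH^m(\Omega)\neq0$. If, in addition, $\Omega$ covers a closed convex projective manifold $M$, then $(-1)^m\chi(M)>0$.
\end{thm}

For example, if $\Omega$ is strictly convex, then any two linked $(m-1)$-spheres in $\p\Omega$ will do.

\begin{rem}
We indicate where the ideas of the proof come from.
\begin{enumerate}
\item[(i)] Lemma \ref{basic} is an estimate of Kodaira--Nakano type for Hessian metrics, in the line of Koszul, Shima \cite{Sh} and Akagawa \cite{Ak}. It uses a potential with bounded gradient, as in Donnelly--Fefferman \cite{DF} and Gromov \cite{Gr}. Flat coefficients were used for the four-dimensional inequality in \cite{T1}. Such estimates hold equally on a simplex, which covers a torus, so by themselves they cannot give a strict inequality.
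\item[(ii)] The use of linked cycles is suggested by the lower bound theorems for simplicial polytopes of Kalai \cite{Ka} and Adiprasito--Nevo--Samper \cite{ANS}, where topology in the boundary produces stresses.
\item[(iii)] The main new step is to solve $d\beta=\alpha$ with $\beta$ supported in a cap. We do this with a weight $|u|^\lambda$ on $\Omega$, and with the weight $(x\cdot Du-u)^{-\lambda}$ on the polar body. We then merge the two weights and remove them by the method of continuity.
\end{enumerate}
\end{rem}

Throughout, $0\in\Omega$. We identify $x$ with $(x,1)\in V$, and affine functions on $\R^n$ with elements of $V^*$. The constant function $1$ corresponds to $\ell_0(z)=z_N$. Forms on $\Omega$ are pulled back to $\cC$ by the radial projection. We write
$$w=x\cdot Du-u\geq|u(0)|>0.$$
For a positive function $W$, the space $L^2(E;W)$ consists of the $E$-valued forms with $\int_\Omega|\alpha|^2W\,d\mathrm{vol}_h<\infty$. Supports are closures in $\Ob$.

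The paper is arranged as follows. Section \ref{est} contains the weighted estimates. We prove Theorem \ref{exist} in Section \ref{pf2} and Theorem \ref{main} in Section \ref{pf1}.

\section{Weighted estimates and solvability in caps}\label{est}

A direct computation from \eqref{MA} gives
\begin{equation}\label{det}
g=(d\log\phi)^2+h,\qquad \det g=\phi^{-2N},\qquad\det H=1,\qquad d\mathrm{vol}_h=|u|^{-N}dx.
\end{equation}
Let $\Omega^*$ be the set of affine functions $\xi$ with $\xi(0)=1$ and $\xi>0$ on $\Ob$. It is a copy of the polar body, and the cone $\cC^*\subset V^*$ over it is the dual cone of $\cC$. We mark with a star the objects \eqref{data} attached to $\Omega^*$.

The next lemma collects known facts. The function $-N\log\phi$ is, up to a constant, the canonical barrier of $\cC$. It is self-concordant, and its Legendre transform is the canonical barrier of $\cC^*$ up to a constant \cite{Hi,Fox}. See \cite[Chapter 2]{NN} for the consequences of self-concordance, and \cite{Lo} for the duality.

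\begin{lem}[Properties of the solution]\label{known}
\begin{enumerate}
\item[(i)] If $z\in\cC$ and $Ng_z(v,v)<1$, then $z+v\in\cC$.
\item[(ii)] The map $\iota$ that sends $x\in\Omega$ to the affine function $y\mapsto1-Du(x)\cdot y/w(x)$ is an isometry from $(\Omega,h)$ onto $(\Omega^*,h^*)$. Moreover $|u^*|\circ\iota=1/w$, and $H^*\circ\iota$ is the inner product dual to $H$.
\end{enumerate}
\end{lem}

By (i),
\begin{equation}\label{dikin}
|d\xi|_g\leq\sqrt N\,\xi\quad\text{in }\cC,\qquad\text{for all }\xi\in\overline{\cC^*}.
\end{equation}
Hence $g$ and $h$ are complete, and every smooth function on $\R^n$ has bounded $h$-gradient in $\Omega$. We also note that
\begin{equation}\label{bdry}
\iota(x)(x)=|u(x)|/w(x)\longrightarrow0\quad\text{as }x\to\p\Omega.
\end{equation}
Thus, as $x\to a\in\p\Omega$, every limit point of $\iota(x)$ vanishes at $a$.

We recall some standard Hilbert space facts; see \cite[Chapter VIII]{De}. Consider forms with values in a fixed vector space that carries a variable inner product, on a Riemannian manifold. Give $d$ its maximal domain. We say that $(\mathrm E_p)$ holds if
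$$\|\alpha\|\leq C(\|d\alpha\|+\|d^*\alpha\|)$$
for all smooth compactly supported $p$-forms. Suppose that the manifold is complete. Then $d+d^*$ is essentially self-adjoint, and $(\mathrm E_p)$ extends to $\Dom d\cap\Dom d^*$. It is equivalent, with a controlled change of constant, to the following statement: for each $p$-form $\alpha\in\Dom d$ there is $\beta\in\Dom d$ with
\begin{equation}\label{solve}
\|\alpha-d\beta\|\leq C\|d\alpha\|,\qquad\|\beta\|\leq C\|\alpha\|.
\end{equation}
Here $\beta=0$ if $p=0$. In particular, $(\mathrm E_p)$ is preserved when the norms are replaced by equivalent ones. Completeness also justifies Stokes' formula:
\begin{equation}\label{stokes}
\int_\Omega\alpha\wedge d\beta=0\quad\text{if }\alpha\in L^2(E^*;W^{-1}),\ d\alpha=0,\text{ and }\beta,d\beta\in L^2(E;W).
\end{equation}

Our first estimate is stated for a general convex potential. It is important that its constants do not depend on the potential.

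\begin{lem}[Basic estimate]\label{basic}
Let $K\subset\Omega$ be open and convex. Let $G$ be smooth on the cone over $K$, with $G(sz)=G(z)-\log s$ for $s>0$ and $\gamma:=D^2G>0$. Let $f$ be smooth on $K$. On $\Lambda^qV^*$-valued forms, use the norm
\begin{equation}\label{norm}
\|\alpha\|^2=\int_K|\alpha|_\gamma^2\,e^{f-(N-2q)G}\det\gamma\,dx.
\end{equation}
There are constants $c_0,C_0>0$, depending only on $n$, such that $(\mathrm E_p)$ holds with constant $C_0$ whenever
$$p<\min\{q,N-q\}\quad\text{and}\quad|df|_\gamma\leq c_0.$$
\end{lem}

The norm \eqref{norm} is the $L^2$ norm for the Riemannian metric $h_G=\gamma-dG^2$ on $K$ and the inner product $e^{f-(N-2q)G}\sqrt{\det\gamma}\,|\cdot|^2_\gamma$ on $\Lambda^qV^*$. By \eqref{det}, for $G=-\log\phi$ and $f=0$ it is the norm defined by $h$ and $H$.

\begin{proof}
Conjugation by $e^{f/2}$ changes $d$ and $d^*$ by operators of norm at most $\frac12\sup|df|_\gamma$. So it suffices to treat $f=0$. Put
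$$t=N-2q,\qquad j=N-p-q.$$
The hypothesis on $p$ says that $j\geq1$ and $t\leq j-1$.

{\it Step 1: Passage to the tube.} Let $\zeta=z+iy$, where $z$ is in the cone over $K$ and $y\in V$. On this tube consider
$$\omega=i\p\db G,\qquad\theta=\p G,$$
and the trivial line bundle with metric $e^{-tG}$. Its curvature is $t\omega$, and its Chern connection has $(1,0)$-part $D'=\p-t\theta\wedge$. Homogeneity gives $\gamma z=-DG$ and $z\cdot DG=-1$. Hence $|\theta|=1$.

Let $\mathcal A$ be the space of smooth complex forms on the tube that are independent of $y$, have compact support in $K$ after projection, and are multiplied by $s^q$ under pullback by $\zeta\mapsto s\zeta$. The operators $\db$, $D'$, $L=\omega\wedge$ and $\theta\wedge$ preserve $\mathcal A$, and so do their formal adjoints.

For $\alpha,\beta\in\mathcal A$, the function $\langle\alpha,\beta\rangle e^{-tG}\det\gamma$ is homogeneous of degree $2q+t-2N=-N$. Define $(\alpha,\beta)$ as its integral over $\{\ell_0=1\}$. Formal adjoints are adjoints for this inner product. Indeed, the error in integrating by parts is the integral of $\operatorname{div}X$, where $X$ is a vector field homogeneous of degree $1-N$. Its fluxes through $\{\ell_0=1\}$ and $\{\ell_0=2\}$ agree, so
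$$\log2\int_{\{\ell_0=1\}}\operatorname{div}X=\int_{\{1<\ell_0<2\}}\operatorname{div}X=0.$$

Let $e^J$ be the standard basis of $\Lambda^qV^*$. Given a $\Lambda^qV^*$-valued $p$-form on $K$, write its pullback to the cone as $\sum\alpha_{IJ}\,dz^I\otimes e^J$. Associate to it
$$\sum\alpha_{IJ}\,d\bar\zeta^I\wedge d\zeta^J\in\mathcal A.$$
This takes $d$ to $2\db$, and multiplies norms by $2^{p+q}$. The cone is the Riemannian product of $(K,h_G)$ and a line, and the inner product on $\Lambda^qV^*$ is constant along the line. Hence $d^*$ commutes with pullback to the cone. It therefore suffices to bound $\|\alpha\|$ by
$$R:=\|\db\alpha\|+\|\db^*\alpha\|$$
for $\alpha\in\mathcal A$ of total degree $p+q$.

{\it Step 2: The estimate.} We use the K\"ahler identities \cite[Chapter VII]{De}
$$[\db^*,L]=iD',\qquad\Delta''=\Delta'-tj,\qquad[L^*,L]=j,$$
where the last two hold in total degree $p+q$. They give
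$$\|D'\alpha\|^2\leq j(j-1)\|\alpha\|^2+R^2,\qquad\|L\alpha\|^2\geq j\|\alpha\|^2.$$
Since $\db\theta=i\omega$, we have $iL\alpha=\db(\theta\wedge\alpha)+\theta\wedge\db\alpha$. Pairing with $L\alpha$, we find
$$i\|L\alpha\|^2=(\theta\wedge\alpha,\,iD'\alpha+L\db^*\alpha)+(\theta\wedge\db\alpha,\,L\alpha).$$
As $|\theta|=1$, it follows that
$$j\|\alpha\|^2\leq\|\alpha\|\big(\|D'\alpha\|+C(n)R\big)\leq\sqrt{j(j-1)}\,\|\alpha\|^2+(C(n)+1)R\|\alpha\|.$$
The lemma follows because $j-\sqrt{j(j-1)}\geq\frac12$.
\end{proof}

From now on $n=2m$. Then $N-2q=1$ for $E=\Lambda^mV^*$. Since $\det H=1$, the dual space $E^*=\Lambda^mV$ is isometric to $\Lambda^{m+1}V^*$, for which $N-2q=-1$. In both cases Lemma \ref{basic} applies to all $p<m$.

Fix $\tau=\tau(n)\in(0,\frac14)$ so small that
\begin{equation}\label{tau}
3\tau\big((1-2\tau)^{-1/2}+\tau^{-1/2}\big)\leq c_0,\qquad\text{and put}\quad\lambda=1-\tau.
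\end{equation}

The next lemma is the key to the paper. We make the flat side of a cap infinitely distant by adding a logarithm to the potential. A form that is smooth across the flat side is then square integrable only for weights that vanish there faster than linearly. No concave weight does this, but the factor $e^f$ in Lemma \ref{basic} leaves just enough room.

\begin{lem}[Solvability in a cap]\label{cap}
Let $\ell$ be a nonconstant affine function, let $K_s=\Omega\cap\{\ell>s\}$, and let $a<b$. Suppose that $\alpha\in L^2(E^*;|u|^\lambda)$ is closed, has degree at least $m+1$, and vanishes outside $K_b$. Then $\alpha=d\beta$ in $\Omega$ for some $\beta\in L^2(E^*;|u|^\lambda)$ that vanishes outside $K_a$.
\end{lem}

\begin{proof}
We may assume that $K_b\neq\emptyset$. Let $p=n-\deg\alpha\leq m-1$, and choose $a<a'<b'<b$. The constants below do not depend on $s\in(a,a')$.

{\it Step 1: A complete potential on the cap.} Put $\ell_s=\ell-s\ell_0$. On the cone over $K_s$ define
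$$G=-\tau\log\phi-(1-2\tau)\log\ell_s-\tau\log\ell_0,\qquad f=3\tau\log(\ell_s/\ell_0).$$
Then
$$\gamma=D^2G=\tau g+(1-2\tau)\frac{d\ell_s^2}{\ell_s^2}+\tau\frac{d\ell_0^2}{\ell_0^2}.$$
This metric is complete, and $|df|_\gamma\leq c_0$ by \eqref{tau}. Let $\|\cdot\|_s$ be the norm \eqref{norm} with $q=m$. By Lemma \ref{basic}, \eqref{solve} holds for this norm in degree $p$.

On $\{\ell_0=1\}$ we have
$$e^{f-G}=\ell_s^{1+\tau}|u|^{1-\lambda}.$$
There, $|d\ell_s|_g+|d\ell_0|_g\leq C$ by \eqref{dikin}. Hence $\gamma\geq\tau g$ and $\det\gamma\leq C\ell_s^{-2}\det g$. Consequently, every $E$-valued form $\sigma$ satisfies
\begin{equation}\label{compare}
\|\sigma\|_s^2\leq C\int_{K_s}|\sigma|^2\,|u|^{-\lambda}(\ell-s)^{\tau-1}\,d\mathrm{vol}_h.
\end{equation}
On $K_{b'}$ the metrics $\gamma$ and $g$ are comparable and $\ell_s$ is bounded below. So on $K_{b'}$ the norm $\|\cdot\|_s$ is equivalent to the norm of $L^2(E;|u|^{-\lambda})$.

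{\it Step 2: Duality.} Let $\sigma$ be a smooth $E$-valued $p$-form with compact support in $\Omega$. Since $(\ell-s)_+^{\tau-1}$ is locally integrable, \eqref{compare} shows that $\|\sigma\|_s$ and $\|d\sigma\|_s$ are finite. By \eqref{solve}, there is a form $\eta$ on $K_s$ with
$$\|\eta\|_s<\infty,\qquad\|\sigma-d\eta\|_s\leq C\|d\sigma\|_s.$$
Let $\rho$ be a smooth function of $\ell$ that vanishes for $\ell\leq b'$ and equals $1$ near $\{\ell\geq b\}$. Then $\rho\eta$ and $d(\rho\eta)$ belong to $L^2(E;|u|^{-\lambda})$. By \eqref{stokes}, $\int\alpha\wedge d\eta=0$. Therefore
$$\Big|\int_\Omega\alpha\wedge\sigma\Big|^2\leq C\|\alpha\|^2\int_{K_s}|d\sigma|^2\,|u|^{-\lambda}(\ell-s)^{\tau-1}\,d\mathrm{vol}_h.$$
The left-hand side does not depend on $s$. Averaging over $s\in(a,a')$ and using $\tau>0$, we obtain
$$\Big|\int_\Omega\alpha\wedge\sigma\Big|^2\leq C\|\alpha\|^2\int_{K_a}|d\sigma|^2\,|u|^{-\lambda}\,d\mathrm{vol}_h.$$
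By the Hahn--Banach and Riesz theorems, there is $\beta\in L^2(E^*;|u|^\lambda)$, vanishing outside $K_a$, such that $\int\beta\wedge d\sigma=\int\alpha\wedge\sigma$ for all $\sigma$. Thus $d\beta=\pm\alpha$ in the sense of distributions.
\end{proof}

We now pass from one cap to a union of faces. For a compact set $\Xi\subset\p\Omega^*$, let
$$A_\Xi=\{x\in\Ob:\xi(x)=0\text{ for some }\xi\in\Xi\}\subset\p\Omega.$$
These compact sets form a family $\cF(\Omega)$ that is closed under finite unions. It is also closed under intersections: $A_\Xi\cap A_{\Xi'}=A_{\Xi''}$, where $\Xi''=\frac12(\Xi+\Xi')\cap\p\Omega^*$.

\begin{lem}[Solvability near a union of faces]\label{faces}
Let $A\in\cF(\Omega)$, let $U$ be an open neighborhood of $A$ in $\Ob$, and let $k\geq m+1$. Then $A$ has an open neighborhood $U'\subset U$ with the following property. Every closed $k$-form in $L^2(E^*;|u|^\lambda)$ supported in $U'$ equals $d\beta$ for some $\beta\in L^2(E^*;|u|^\lambda)$ supported in $U$.
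\end{lem}

\begin{proof}
We use descending induction on $k$. The case $k=n+1$ is trivial. Assume the lemma in degree $k+1$ for all $A$ and $U$. Fix $U$, and call a member of $\cF(\Omega)$ \emph{good} if it has a neighborhood $U'$ as in the statement. The empty set is good, with $U'=\emptyset$.

Let $A=A_\Xi\subset U$ and $\xi\in\Xi$. For small $\e>0$ we have $\Ob\cap\{\xi\leq2\e\}\subset U$. By Lemma \ref{cap}, the set $\Ob\cap\{\xi<\e\}$ has the property required of $U'$. It contains $A_{\{\xi'\}}$ for all $\xi'$ near $\xi$. By compactness of $\Xi$, the set $A$ is a finite union of good sets. It remains to show that the union of two good sets is good.

Let $A_1,A_2$ be good, with neighborhoods $U_1,U_2$. Apply the induction hypothesis to $A_1\cap A_2$ and $U_1\cap U_2$ to get a neighborhood $U_{12}\subset U_1\cap U_2$. The compact sets $A_1\setminus U_{12}$ and $A_2\setminus U_{12}$ are disjoint. Choose $\rho\in C^\infty(\R^n)$ equal to $1$ on an open set $O_1$ containing the first and to $0$ on an open set $O_2$ containing the second. Put
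$$U'=U_{12}\cup(U_1\cap O_1)\cup(U_2\cap O_2).$$
Let $\alpha$ be a closed $k$-form in $L^2(E^*;|u|^\lambda)$ supported in $U'$. Since $|d\rho|_h$ is bounded, $d\rho\wedge\alpha$ lies in the same weighted space. It is closed and supported in $U_{12}$. Hence $d\rho\wedge\alpha=d\sigma$ with $\sigma$ supported in $U_1\cap U_2$. Now
$$\alpha=(\rho\alpha-\sigma)+((1-\rho)\alpha+\sigma).$$
The two terms are closed and are supported in $U_1$ and $U_2$, respectively. Each has a primitive supported in $U$.
\end{proof}

By Lemma \ref{known}(ii), Lemma \ref{faces} applied to $\Omega^*$ is a statement about forms in $L^2(E;w^{-\lambda})$. The last lemma of this section joins the two weights.

\begin{lem}[A barrier joining the two weights]\label{weight}
Let $U\subset\Ob$ and $U_1^*\subset\overline{\Omega^*}$ be nonempty and relatively open. Assume that $\xi(x)\geq c_1>0$ for all $x\in U$ and $\xi\in U_1^*$. Let $U^*$ have closure in $U_1^*$. Then there is $f\in C^\infty(\Omega)$ with bounded $|df|_h$ such that
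\begin{enumerate}
\item[(i)] $e^{-f}\leq C|u|^\lambda$ in $U\cap\Omega$, and $e^f\leq Cw^{-\lambda}$ in $\iota^{-1}(U^*)$;
\item[(ii)] $(\mathrm E_p)$ holds in $L^2(E;e^{sf})$ for all $p\neq m$ and $s\in[0,1]$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $\mu\in(\lambda,1)$ and $r>N$ with $\mu(1-N/r)\geq\lambda$. Let
$$B=\{t\xi:\xi\in U_1^*\cap\Omega^*,\ \tfrac12<t<2\}\subset\cC^*,$$
and define
$$\psi(z)=\Big(\int_B\xi(z)^{-r}\,d\xi\Big)^{-1/r},\qquad f=\mu\log(\psi/\phi).$$
The function $\psi$ is smooth, positive and homogeneous of degree one on $\cC$. Let $\mathbb E$ denote the average over $B$ with weight $\xi(z)^{-r}$. Then
$$d\log\psi=\mathbb E\,\frac{d\xi}{\xi},\qquad-D^2\log\psi=(1+r)\,\mathbb E\,\frac{d\xi^2}{\xi^2}-r\Big(\mathbb E\,\frac{d\xi}{\xi}\Big)^2.$$
By \eqref{dikin}, $|df|_h$ is bounded and
\begin{equation}\label{hess}
0\leq-D^2\log\psi\leq(1+r)Ng.
\end{equation}

(i) In $U\cap\Omega$, the function $\psi$ is bounded below. So $e^{-f}\leq C|u|^\mu\leq C|u|^\lambda$ there.

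Next let $\xi_0=\iota(x)\in U^*$, and let $\mathcal E=\{v\in V^*:Ng^*_{\xi_0}(v,v)<1\}$. By Lemma \ref{known}(i) for $\Omega^*$, every $v\in\mathcal E$ satisfies $|v|\leq\xi_0$ on $\Ob$. In particular, $\mathcal E$ is bounded independently of $x$. Hence $\xi_0+\delta\mathcal E\subset B$ for some $\delta\in(0,1)$ independent of $x$. By \eqref{det} and Lemma \ref{known}(ii), the volume of $\mathcal E$ is a constant multiple of $w(x)^{-N}$. For $\xi\in\xi_0+\delta\mathcal E$, we have $\xi(x)\leq2|u(x)|/w(x)$ by \eqref{bdry}. Therefore
$$\psi^{-r}\geq C^{-1}(|u|/w)^{-r}w^{-N}\quad\text{at }x.$$
This gives $e^f\leq Cw^{-\mu(1-N/r)}\leq Cw^{-\lambda}$.

(ii) Apply Lemma \ref{basic} on $K=\Omega$, with no extra weight, to
$$G=-(1-s\mu)\log\phi-s\mu\log\psi.$$
By \eqref{hess} and $\mu<1$, the metric $D^2G$ is comparable to $g$. The norm \eqref{norm} is thus equivalent to that of $L^2(E;e^{sf})$ when $q=m$, and to that of $L^2(E^*;e^{-sf})$ when $q=m+1$. So $(\mathrm E_p)$ holds in both spaces for $p<m$.

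The Hodge star, combined with $H$ and the weight, maps $p$-forms in the second space isometrically onto $(n-p)$-forms in the first. It interchanges $d$ and $d^*$ up to sign. This gives $(\mathrm E_p)$ in the first space for $p>m$.
\end{proof}

\section{Proof of Theorem \ref{exist}}\label{pf2}

\begin{proof}[Proof of Theorem \ref{exist}]
Let $S'$ be the support of $c$. We construct closed forms $Z$ and $Z'$ that reach the boundary only near the faces through $S$ and $S'$, respectively, and whose pairing is a linking number.

{\it Step 1: Choice of neighborhoods.} Let $\Xi$ be the set of $\xi\in\p\Omega^*$ that vanish somewhere on $S$, and let $A=A_\Xi$. Let $A^*$ be the set of $\xi\in\p\Omega^*$ that vanish somewhere on $S'$. Then
$$S\subset A\in\cF(\Omega),\qquad A^*\in\cF(\Omega^*).$$
If $\xi(a)=0$ for some $a\in A$ and $\xi\in A^*$, then $S$ is joined to $S'$ through $a$ by at most two segments in $\p\Omega$. This is excluded by (ii). In particular, $A\cap S'=\emptyset$. By compactness, there are relatively open sets $U_1\supset A$ and $U_1^*\supset A^*$ such that
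$$\xi(x)\geq c_1>0\quad\text{for all }x\in U_1,\ \xi\in U_1^*.$$

Fix a closed ball $B_0\subset\Omega$ centered at $0$. For $O\subset\p\Omega$, write
$$\widehat O=B_0\cup\{tx:x\in O,\ 0\leq t\leq1\}.$$
Choose disjoint compact neighborhoods $O_1$ of $S$ and $O_1'$ of $S'$ in $\p\Omega$, with $O_1\subset U_1$ and $O_1'\cap A=\emptyset$. Put $U=U_1\setminus\widehat{O_1'}$. This is an open neighborhood of $A$.

The set $\widehat{O_1}\setminus U_1$ is compact in $\Omega$. By \eqref{bdry}, the set $U_1\cap\iota^{-1}(U_1^*)$ is relatively compact in $\Omega$. So $A^*$ has an open neighborhood $U^*$, with closure in $U_1^*$, such that
\begin{equation}\label{disjoint}
U\cap\widehat{O_1'}=\emptyset,\qquad\iota^{-1}(U^*)\cap(U\cup\widehat{O_1})=\emptyset.
\end{equation}
Let $f$ be given by Lemma \ref{weight}. Let $U'\subset U$ and $U^{*\prime}\subset U^*$ be given by Lemma \ref{faces} in degree $m+1$, applied to $A$ in $\Omega$ and to $A^*$ in $\Omega^*$.

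All supporting functions at points of $S'$ belong to $U^{*\prime}$. By compactness, the same holds at nearby boundary points. In view of \eqref{bdry}, we can choose compact neighborhoods $O\subset O_1$ of $S$ and $O'\subset O_1'$ of $S'$, and a compact set $X$ with $B_0\subset X\subset\Omega$, such that
\begin{equation}\label{tails}
(\widehat O\cap\Omega)\setminus X\subset U',\qquad(\widehat{O'}\cap\Omega)\setminus X\subset\iota^{-1}(U^{*\prime}).
\end{equation}

{\it Step 2: Linking forms.} Identify $\p\Omega$ with the unit sphere by the radial projection $\pi$. By (i) and de Rham's theorem, there is a closed $(m-1)$-form on $\p\Omega\setminus S$ with nonzero period on $c$. Multiply it by a cutoff function that vanishes near $S$ and equals $1$ outside $O$. We obtain a smooth form $\sigma$ on $\p\Omega$ such that $d\sigma$ is supported in $O$.

The Poincar\'e dual of $c$ is represented by a closed $m$-form supported in the interior of $O'$. Since $c$ bounds in $\p\Omega$, this form equals $d\sigma'$ for a smooth form $\sigma'$ on $\p\Omega$. Then
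$$\int_{\p\Omega}\sigma\wedge d\sigma'=\pm\int_c\sigma\neq0.$$
Let $\rho,\rho'$ be smooth radial functions that vanish near $0$ and equal $1$ outside $B_0$, with $\rho'=1$ near the support of $\rho$. Define closed $m$-forms on $\Omega$ by
$$T=d(\rho\,\pi^*\sigma),\qquad T'=d(\rho'\,\pi^*\sigma').$$
They are supported in $\widehat O$ and $\widehat{O'}$. Moreover, $T\wedge T'=d\rho\wedge\pi^*(\sigma\wedge d\sigma')$. Hence $T\wedge T'$ is supported in $B_0$ and
\begin{equation}\label{link}
\int_\Omega T\wedge T'\neq0.
\end{equation}

{\it Step 3: Two square integrable cocycles.} Take $e\in E^*$ and $e'\in E$ with $\langle e,e'\rangle=1$. Take $\eta\in C_c^\infty(\Omega)$ equal to $1$ near $X$. The $(m+1)$-forms $d\eta\wedge T\otimes e$ and $d\eta\wedge T'\otimes e'$ are closed. By \eqref{tails}, they are compactly supported in $U'\cap\Omega$ and $\iota^{-1}(U^{*\prime})$. Lemma \ref{faces} gives
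\begin{alignat*}{3}
d\eta\wedge T\otimes e&=d\beta,\qquad&\beta&\in L^2(E^*;|u|^\lambda),\qquad&\beta&=0\text{ outside }U,\\
d\eta\wedge T'\otimes e'&=d\beta',&\beta'&\in L^2(E;w^{-\lambda}),&\beta'&=0\text{ outside }\iota^{-1}(U^*).
\end{alignat*}
The $m$-forms
$$Z=\eta T\otimes e-\beta,\qquad Z'=\eta T'\otimes e'-\beta'$$
are closed. By Lemma \ref{weight}(i), $Z\in L^2(E^*;e^{-f})$ and $Z'\in L^2(E;e^f)$. By \eqref{disjoint}, the terms containing $\beta$ or $\beta'$ do not contribute to $Z\wedge Z'$. Thus
$$\int_\Omega Z\wedge Z'=\int_\Omega T\wedge T'\neq0.$$
By \eqref{stokes},
\begin{equation}\label{notexact}
Z'\text{ is not the differential of a form in }L^2(E;e^f).
\end{equation}

{\it Step 4: Removing the weight.} Multiplication by $e^{sf/2}$ identifies $L^2(E;e^{sf})$ with $L^2(E;1)$. It turns $d$ into
$$d_s=d-\tfrac s2\,df\wedge.$$
Since $|df|_h$ is bounded, the self-adjoint operators $d_s+d_s^*$ have a common domain. They depend affinely on $s$ and differ by bounded operators.

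Let $P_s$ be the restriction of $d_s+d_s^*$ to forms whose degrees have the parity of $m+1$. It takes values in forms whose degrees have the parity of $m$. Since $d_s^2=0$, for $\alpha=\sum\alpha_p$ in its domain we have
$$\|P_s\alpha\|^2=\sum_p\big(\|d_s\alpha_p\|^2+\|d_s^*\alpha_p\|^2\big).$$
None of these degrees equals $m$. So Lemma \ref{weight}(ii) gives $\|\alpha\|\leq C\|P_s\alpha\|$. The constant is locally uniform in $s$ by perturbation, and hence uniform on $[0,1]$. By the method of continuity \cite[Theorem 5.2]{GT}, $P_1$ is onto if $P_0$ is onto.

Lemma \ref{weight}(ii) with $s=0$ shows that
\begin{equation}\label{vanish}
\cH^p(\Omega)=0\quad\text{for }p\neq m.
\end{equation}
The range of $P_0$ is closed, and by \eqref{vanish} its orthogonal complement is $\cH^m(\Omega)$. Suppose that $\cH^m(\Omega)=0$. Then $P_0$ is onto, and so is $P_1$. Hence
$$e^{f/2}Z'=d_1\alpha+d_1^*\alpha$$
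for some $\alpha$ in the domain of $P_1$. The left-hand side is $d_1$-closed, and therefore orthogonal to the range of $d_1^*$. So is $d_1\alpha$. Thus $d_1^*\alpha=0$, and $Z'=d(e^{-f/2}\alpha)$. This contradicts \eqref{notexact}. We conclude that $\cH^m(\Omega)\neq0$.

{\it Step 5: The Euler characteristic.} Suppose that $M=\Omega/\Gamma$ is closed. Lift $\Gamma$ to the group of linear maps of $V$ that have determinant $\pm1$ and preserve $\cC$. By \eqref{det} and uniqueness for \eqref{MA}, the function $\phi$ is $\Gamma$-invariant. Hence $h$ descends to $M$, and $(E,H)$ descends to a flat vector bundle of rank $\binom Nm$ with a fiber metric.

On $M$, the operator $d+d^*$ from even to odd forms with values in this bundle has index $\binom Nm\chi(M)$. Atiyah's $L^2$ index theorem \cite{At} states that this index equals $\sum_p(-1)^p\dim_\Gamma\cH^p(\Omega)$, where $\dim_\Gamma$ is the von Neumann dimension. By \eqref{vanish},
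$$\binom Nm(-1)^m\chi(M)=\dim_\Gamma\cH^m(\Omega).$$
A nonzero closed $\Gamma$-invariant space of $L^2$ forms has positive von Neumann dimension. Therefore $(-1)^m\chi(M)>0$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{pf1}

We use the following consequence of the structure theorem of Islam and Zimmer \cite{IZ}; see also Weisman \cite{We}.

\begin{thm}[\cite{IZ,We}]\label{structure}
Let $\Gamma$ be a discrete group of projective transformations acting cocompactly on $\Omega$. Assume that $\Gamma$ is hyperbolic relative to a finite family of infinite proper subgroups. Then there is a continuous map $\Pi$ from $\p\Omega$ onto the Bowditch boundary of $\Gamma$ that sends each nontrivial line segment in $\p\Omega$ to a single parabolic point.
\end{thm}

Below, $\check H$ denotes reduced \v Cech cohomology with real coefficients.

\begin{lem}\label{cut}
Let $Y\subset\R^n$ be compact, with $\check H^k(Y)\neq0$ for some $k\geq1$. Then $Y$ contains a compact set $Y'$ with $\check H^{k-1}(Y')\neq0$.
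\end{lem}

\begin{proof}
Fix a nonzero class in $\check H^k(Y)$. By the continuity of \v Cech cohomology and Zorn's lemma, there is a minimal compact set $Y_0\subset Y$ on which the class is nonzero. It has more than one point, so it is the union of two proper closed subsets $Y_1,Y_2$. The class vanishes on both. By the Mayer--Vietoris sequence, $Y'=Y_1\cap Y_2$ is nonempty and $\check H^{k-1}(Y')\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first find a compact set $Y\subset\p\Omega$ that disconnects $\p\Omega$ and meets no nontrivial segment in $\p\Omega$.

Finite peripheral subgroups may be discarded. If none remains, then $\Gamma$ is hyperbolic and $\Omega$ is strictly convex \cite{Be}. In this case, let $Y$ be the intersection of $\p\Omega$ with a hyperplane through $0$.

Otherwise, apply Theorem \ref{structure}. The Bowditch boundary is a compact metrizable space with more than one point, and it has countably many parabolic points. Compose $\Pi$ with a nonconstant continuous real function on that boundary. We get a nonconstant continuous function $v$ on $\p\Omega$ that takes only countably many values on the union of all nontrivial segments in $\p\Omega$. Choose $t$ strictly between $\min v$ and $\max v$ and outside this countable set. Then $Y=\{v=t\}$ has the required properties.

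Since $\p\Omega$ is a sphere of dimension $2m-1$, Alexander duality gives $\check H^{2m-2}(Y)\neq0$. Applying Lemma \ref{cut} $m-1$ times, we obtain a compact set $S\subset Y$ with $\check H^{m-1}(S)\neq0$. By Alexander duality again,
$$\widetilde H_{m-1}(\p\Omega\setminus S;\R)\cong\check H^{m-1}(S)\neq0.$$
Let $c$ be a cycle representing a nonzero class. Then hypothesis (i) of Theorem \ref{exist} holds. Hypothesis (ii) holds because $S$ is disjoint from the support of $c$ and meets no nontrivial segment in $\p\Omega$. Theorem \ref{exist} now gives $(-1)^m\chi(M)>0$.
\end{proof}

\end{document}
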